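# Tensor products of arbitrary finite categorical $\mathfrak{sl}_k$-actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an abelian tensor product of arbitrary finite $\mathfrak{sl}_k$-categorifications. It is standardly stratified, functorial, associative and compatible with gradings. This solves the existence problem of Losev and Webster for finite categories in type A. For the minimal categorifications of irreducible representations it recovers the categories of Webster and of Sartori and Stroppel.

## 1. Introduction

Fix $k\ge2$ and an algebraically closed field $\mathbb K$ in which $k$ is invertible. Let $\mathcal U$ be the Kac–Moody 2-category of $\mathfrak{sl}_k$. Its definitions in [KL] and [R] agree by [B]. A *finite categorification* is the category of finite-dimensional modules over a finite-dimensional algebra, equipped with an action of $\mathcal U$ in which the dots are nilpotent. Equivariant always means strongly equivariant, as in [LW, §3.1].

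### Previous results

Webster [W1] categorified tensor products of irreducible representations, and Losev and Webster [LW] characterized his categories by axioms. Sartori and Stroppel [SS, Theorem 1.1] realized them in type A as subquotients $\mathcal Q_I^{\boldsymbol\lambda}$ of category $\mathcal O$, with graded lifts. In these results each factor is the *minimal* categorification of an irreducible representation, the one whose highest weight category is $\mathrm{Vect}$.

Losev and Webster also gave axioms for a tensor product of arbitrary categorifications, and left its existence open [LW, last remark of §3.2]. The same gluing problem is raised in the introduction of [SS].

Rouquier has announced a tensor product in an $A_\infty$ setting and conjectured that an abelian version exists; see [M1]. McMillan [M1, M2] constructed an abelian product for $\mathfrak{sl}_2$, under freeness hypotheses, when one factor is the vector 2-representation. Ebert and Rouquier [ER] treated the product of the vector and regular 2-representations. Miemietz and Torzewska [MT] tensor representations of 2-categories carrying a comonoidal structure, but do not supply such a structure on $\mathcal U$.

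### The new result

We allow all factors to be arbitrary. Given finite categorifications $\mathcal C^1,\dots,\mathcal C^m$, write their Deligne product as
$$\mathcal C=\mathcal C^1\boxtimes\dots\boxtimes\mathcal C^m=\bigoplus_p\mathcal C_p,$$
where $p=(p^1,\dots,p^m)$ runs over tuples of weights. The symbols $E_{i,j},F_{i,j},\alpha_{i,j}$ denote $E_i,F_i,\alpha_i$ in the $j$-th factor. The *inverse dominance order* is
$$p\preceq q\iff p^1+\dots+p^j\ge q^1+\dots+q^j\text{ for all }j,\text{ with equality for }j=m.$$

**Theorem.** There is a finite categorification $\mathcal T=\mathcal C^1\otimes\dots\otimes\mathcal C^m$ with the following properties.

**(a)** $\mathcal T$ is standardly stratified for $\preceq$, with strata $\mathcal C_p$. That is, there are Serre quotient functors $\mathcal T_{\preceq p}\to\mathcal C_p$ with kernels $\mathcal T_{\prec p}$ and exact left adjoints $\Delta_p$. For $Z\in\mathcal C_p$ indecomposable projective, the kernel of the projective cover of $\Delta_pZ$ is filtered by objects $\Delta_qZ'$ with $q\succ p$ and $Z'$ projective.

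**(b)** The functor $E_i\Delta_p$ has a filtration whose subquotients, from bottom to top, are $\Delta_{p+\alpha_{i,j}}E_{i,j}$ for $j=m,\dots,1$. The functor $F_i\Delta_p$ has one with subquotients $\Delta_{p-\alpha_{i,j}}F_{i,j}$ for $j=1,\dots,m$. The dots preserve these filtrations and induce the dots of the factors. In particular $[\mathcal T]\cong\bigotimes_j[\mathcal C^j]$ as $\mathfrak{sl}_k$-modules.

**(c)** The product is functorial for exact equivariant functors. Up to equivariant equivalence, it is associative and has the trivial categorification $\mathrm{Vect}$ as a unit.

**(d)** Graded lifts of the factors give a graded lift of $\mathcal T$. Let $v$ denote the grading shift. For suitable lifts of the $\Delta_p$, the $j$-th subquotients in (b) are shifted by $v^{-\sum_{l<j}(\alpha_i,p^l)}$ and $v^{\sum_{l>j}(\alpha_i,p^l)}$, respectively. Thus the lift categorifies the coproduct
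$$E_i\mapsto E_i\otimes1+K_i^{-1}\otimes E_i,\qquad F_i\mapsto F_i\otimes K_i+1\otimes F_i.$$

**(e)** If $\mathbb K=\mathbb C$ and $\mathcal C^j$ is the minimal categorification of $V(\lambda^{(j)})$, then $\mathcal T$ is equivariantly equivalent to $\mathcal Q_I^{\boldsymbol\lambda}$.

Parts (a) and (b) contain the axioms (TPC1′)–(TPC3′) of [LW]. We do not claim uniqueness for general factors, higher coherence of the equivalences in (c), or a comparison with the products of Rouquier and McMillan.

The proof first shows that singular Soergel bimodules act on every finite categorification. We then coinduce this action from $S_{n_m}\times\dots\times S_{n_1}$ to $S_{n_1+\dots+n_m}$. This replaces the parabolic induction of [SS], and does not require the factors to lie in category $\mathcal O$.

## 2. Categorifications as modules over Soergel bimodules

Let $R=\mathbb K[x_1,\dots,x_n]$ with $\deg x_r=2$, and let $\Lambda=R^{S_n}$. Compositions may have zero parts, and we freely append zeros. Let $P(k,n)$ be the set of compositions of $n$ with $k$ parts. A composition $\mu$ divides the variables into consecutive blocks. Let $R^\mu$ be the invariant ring of its Young subgroup, and put $\chi_i(t)=\prod(t-x_r)$, the product over block $i$.

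All bimodules are finitely generated and graded, and $\Lambda$ acts identically on both sides. Juxtaposition denotes tensor product. The space $\operatorname{Hom}$ includes maps of all degrees. We suppress grading shifts until §7.

Let $\mathcal S(\nu,\mu)$ be the category of singular Soergel $(R^\nu,R^\mu)$-bimodules [Wi]. These are generated, under tensor products, sums, shifts and summands, by the induction and restriction bimodules between the rings $R^\lambda$. The inclusions between these rings are free Frobenius extensions. So every $B\in\mathcal S(\nu,\mu)$ is projective on both sides and has a two-sided dual $B^\vee\in\mathcal S(\mu,\nu)$.

Put
$$E_i=R^\mu[t]/(\chi_i(t))\in\mathcal S(\mu,\mu-\alpha_i),\qquad F_i=R^\mu[t]/(\chi_{i+1}(t))\in\mathcal S(\mu,\mu+\alpha_i).$$
The right action transfers the root $t$ from block $i$ to block $i+1$ for $E_i$, and from block $i+1$ to block $i$ for $F_i$.

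We use the following results of Khovanov and Lauda [KL, §§3, 6], which hold in every rank. We lift the $\mathfrak{sl}_k$-weights in the appropriate coset of the root lattice to vectors in $\mathbb Z^k$ with sum $n$.

**(U1)** These bimodules define a 2-functor $\Psi$ on $\mathcal U$, which kills weights with a negative entry. Dots act by $t$. The crossing $F_iF_l\to F_lF_i$ acts on polynomials in the two dots by a formula independent of the weight. It is a divided difference, up to a fixed sign, if $i=l$. Otherwise it is the interchange of the variables followed by multiplication by a fixed polynomial.

**(U2)** The algebra $\operatorname{End}_{\mathcal U}(1_\mu)$ is generated by bubbles. For each $i$, the two orientations of bubbles form mutually inverse power series. Up to signs, $\Psi$ sends these series to $(c_i/c_{i+1})^{\pm1}$, where $c_i(z)=\prod(1-x_rz)$ over block $i$.

**(U3)** By the categorical commutation relations, every word in the $E_i,F_i$ is a summand of a sum of words of the form $F\cdots F\,E\cdots E$.

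**Lemma 1.** If $\nu,\mu\in P(N,n)$, every object of $\mathcal S(\nu,\mu)$ is a summand of a sum of words in the $E_i,F_i$ with $i<N$.

*Proof.* Between $(\dots,b,a,\dots)$ and $(\dots,b+a,0,\dots)$, the powers $E_i^a$ and $F_i^a$ are the ring $R^{(\dots,b,1^a,\dots)}$. This is a sum of shifts of $R^{(\dots,b,a,\dots)}$. So summands of words can move zero parts, split blocks and merge blocks. This proves the assertion if all $i$ are allowed.

Now apply (U3). A nonzero word $F\cdots FE\cdots E$ starting at $\mu$ contains no $E_i$ with $i\ge N$, because the blocks after the $N$-th are empty. It contains no $F_i$ with $i\ge N$, because it ends at $\nu$. ∎

A *module of degree $n$* is a finite abelian category $\bigoplus_{\mu\in P(k,n)}\mathcal A_\mu$ with a linear action of the 2-category $(\mathcal S(\nu,\mu))_{\nu,\mu\in P(k,n)}$, such that the positive-degree part $\Lambda_+$ acts by zero. Via $\Psi$ it is a finite categorification. Indeed $t^n$ acts by zero, since $t$ is a root of $\chi_1\cdots\chi_k$.

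**Proposition 2.** Let $\mathcal A$ be a finite categorification whose weights lie in one coset of the root lattice. For all large $n$ in the corresponding class modulo $k$, it comes from a module of degree $n$. This module structure is unique up to equivalence, and equivariant functors between modules of degree $n$ are module functors.

The proof extends Webster's proof that $\Psi$ is full [W2]. Compare [BL] for $\mathfrak{sl}_2$.

*Proof.* Extend $\Psi$ linearly to $\widehat{\mathcal U}=\mathcal U\otimes\Lambda$, and let $\Lambda_+$ act by zero on $\mathcal A$. By Lemma 1 it suffices to prove the following for all words $u,u'$: the map $\Psi$ on $\operatorname{Hom}_{\widehat{\mathcal U}}(u,u')$ is surjective, and for large $n$ its kernel acts by zero on $\mathcal A$.

First let $u=u'=1_\mu$. By (U2), the image contains the coefficients of all $(c_i/c_{i+1})^{\pm1}$ and of $c_1\cdots c_k$. Hence it contains those of $c_i^k$. As $k$ is invertible, it contains those of $c_i$, so it equals $R^\mu$.

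The source is commutative with at most $k$ generators in each positive even degree. The target is a polynomial ring with exactly $k$ generators in each positive even degree up to $2\min_i\mu_i$. So the kernel lies in degrees greater than $2\min_i\mu_i$.

On $\mathcal A$ the bubble series are polynomials, since dots are nilpotent. They are units in a polynomial ring over a commutative ring, so their nonconstant coefficients are nilpotent. There is therefore a $d$, independent of $n$, such that all elements of $\operatorname{End}_{\widehat{\mathcal U}}(1_\mu)$ of degree greater than $d$ act by zero. Choose $n$ so large that $2\min_i\mu_i\ge d$ for all weights $\mu$ of $\mathcal A$.

In general, adjunction reduces us to $u=1_\mu$. The assertion is trivial if $\mu\notin P(k,n)$, and we use descending induction on $\mu$. By (U3), we may assume that $u'=1_\mu$, which is done, or that $u'=wE_i1_\mu$. In the latter case biadjunction gives
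$$\operatorname{Hom}(1_\mu,wE_i)\cong\operatorname{Hom}(1_{\mu+\alpha_i},E_iw),$$
compatibly with $\Psi$ and with the action on $\mathcal A$. The induction hypothesis applies. ∎

For the trivial categorification one can take $d=0$. It is therefore a module of degree $k$, concentrated in weight $(1,\dots,1)$. We denote this module by $\mathbf 1$.

## 3. Pure filtrations

An action of bimodules on an abstract category need not preserve exact sequences of bimodules. We therefore need split sequences, and will obtain them from the following notion.

A finite filtration $(M_r)$ of an $(R^\nu,R^\mu)$-bimodule $M$ is *pure* if, for all $B\in\mathcal S(\nu,\mu)$, the graded dimensions satisfy
$$\operatorname{gdim}\operatorname{Hom}(B,M)=\sum_r\operatorname{gdim}\operatorname{Hom}(B,M_r/M_{r-1}).$$
We call the $M_r/M_{r-1}$ the *pieces*. A short exact sequence is pure if its two-step filtration is.

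Left exactness always gives $\le$. So purity means that every $\operatorname{Hom}(B,-)$ is exact on all short exact sequences of subquotients of the filtration. Purity is preserved by coarsening, by passing to subquotients of the filtration, and by refining along pure filtrations of the pieces. By adjunction, it is preserved by tensoring on either side with singular Soergel bimodules.

For a sequence $a=(a_1,\dots,a_n)$ in which $i$ occurs $\lambda_i$ times, let $R_a$ be the $(R,R^\lambda)$-bimodule $R$ with right action $\chi_i(t)\mapsto\prod_{a_r=i}(t-x_r)$. Permutations are the sequences of content $(1^n)$. A filtration of an $R$-bimodule by shifts of the $R_w$, $w\in S_n$, is *admissible* if $R_w$ never occurs below $R_{w'}$ with $w>w'$ in the Bruhat order.

Let $\pi_\lambda(w)$ be obtained from $w$ by replacing each entry by the number of its $\lambda$-block. We need two observations.

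**(i)** The map $\pi_\lambda$ is order preserving from the Bruhat order to the lexicographic order. This is immediate for a single Bruhat-increasing transposition.

**(ii)** The bimodule $R_a\otimes_{R^\lambda}R$ has an admissible filtration with pieces $R_w$, $w\in\pi_\lambda^{-1}(a)$. To see this, adjoin the right-hand variables $y_1,\dots,y_n$ successively. On each piece already constructed, the next variable $y$ is adjoined as a root of a product of distinct factors $y-x_r$. Filter with pieces $y=x_r$, with $r$ increasing from bottom to top. The resulting order is lexicographic in $w^{-1}$, and this refines the Bruhat order.

The next argument is a version of Soergel's proof of the Hom formula [So].

**Lemma 3.** A filtration of $M$ is pure if the induced filtration of $R\otimes_{R^\nu}M\otimes_{R^\mu}R$ has an admissible refinement.

*Proof.* If $w,w'$ are Bruhat incomparable, they do not differ by a transposition. Their graphs then meet in codimension at least two. The ideal of one graph thus has depth at least two on the coordinate ring of the other, so $\operatorname{Ext}^1_{R\otimes R}(R_w,R_{w'})=0$. Hence, by interchanging adjacent pieces, an admissible filtration can be sorted according to any linear extension of the Bruhat order.

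Let $M'$ have an admissible filtration. Using (i), sort it so that the fibres of $\pi_\lambda$ are intervals, in lexicographic order. The subquotient for the fibre of $a$ is free as a left $R$-module, and $R^\lambda$ acts on its right as on $R_a$. The last assertion can be checked over $\operatorname{Frac}R$, where it holds because $\operatorname{Frac}(R)\otimes_\Lambda R$ is a product of fields. So this subquotient restricts to a sum of shifts of $R_a$.

By (i) and (ii), $M'\otimes_{R^\lambda}R$ therefore has an admissible filtration whose graded multiplicities depend linearly on those of $M'$. Also, $\operatorname{Hom}(R,M')$ is the sum of the pieces labelled by the identity, since these lie at the bottom.

Let $B$ be a product of bimodules $R\otimes_{R^\lambda}R$. It follows that
$$\operatorname{gdim}\operatorname{Hom}(B,M')=\operatorname{gdim}\operatorname{Hom}(R,M'B^\vee)$$
is a linear function of the multiplicities of $M'$. It is thus additive along admissible filtrations.

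Finally, each $R^\lambda$ is a summand of $R$ as an $R^\lambda$-bimodule. So every object of $\mathcal S(\nu,\mu)$ is a summand of a sum of restrictions of such products $B$. The Frobenius property identifies $\operatorname{Hom}(\operatorname{Res}B,M)$ with $\operatorname{Hom}(B,R\otimes_{R^\nu}M\otimes_{R^\mu}R)$, up to a fixed shift. The lemma follows. ∎

## 4. Filtrations relative to a Young subgroup

Fix $n=n_1+\dots+n_m$. Divide the variables into consecutive intervals of sizes $n_m,\dots,n_1$, **in this order**, and let $L$ be the corresponding Young subgroup. The interval of size $n_j$ belongs to *factor $j$*.

A *label* is a tuple $p=(p^1,\dots,p^m)$, where $p^j$ is a composition of $n_j$. Pad these to a common length, and put
$$\bar p=(p^m|\cdots|p^1),\qquad R^p=R^{\bar p},\qquad |p|=\sum_jp^j.$$
Let $\Xi_\mu$ be the finite set of labels with $|p|=\mu$, ordered by $\preceq$. Let $\chi_{i,j}$ be the polynomial of block $i$ in factor $j$.

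Let $\mathcal S_L(\nu,p)\subset\mathcal S(\bar\nu,\bar p)$ consist of the summands of sums of outer tensor products of singular Soergel bimodules for the factors. On these bimodules $R^L$ acts identically on both sides.

For $p\in\Xi_\mu$, let $D_p$ be the $(R^p,R^\mu)$-bimodule $R^p$ with right action $\chi_i\mapsto\prod_j\chi_{i,j}$. For a label $\nu$, let $\hat\nu\in\Xi_{\bar\nu}$ place each $\nu^j$ in the positions it occupies in $\bar\nu$. Then $\hat\nu$ is the largest element of $\Xi_{\bar\nu}$, and $D_{\hat\nu}$ is the identity bimodule $R^\nu$.

**Supports.** The set $\Xi_\mu$ indexes the double cosets $L\backslash S_n/S_\mu$. Galois theory gives
$$\operatorname{Frac}(\Lambda)\otimes_\Lambda R^L\otimes_\Lambda R^\mu=\prod_{p\in\Xi_\mu}\operatorname{Frac}(R^p).$$
So a $\Lambda$-torsion-free $(R^\nu,R^\mu)$-bimodule $M$ decomposes over $\operatorname{Frac}\Lambda$ into components indexed by $\Xi_\mu$. Let $\Gamma_UM$ consist of the elements of $M$ supported on $U\subset\Xi_\mu$. Maps between torsion-free bimodules with disjoint supports vanish. By flatness, $\Gamma_U$ commutes with left tensoring by $\mathcal S_L$.

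For $X,X'\in\mathcal S_L(\nu,p)$, the bimodule $XD_p$ is supported on $p$. Since $R^L$ and $R^\mu$ generate the field $\operatorname{Frac}R^p$, we have
$$\operatorname{Hom}(XD_p,X'D_p)=\operatorname{Hom}(X,X').\tag{1}$$

**Lemma 4.** The bimodule $D_qF_i$ has a pure filtration with pieces, from bottom to top, $F_{i,j}D_{q+\alpha_{i,j}}$ for $j=m,\dots,1$. The bimodule $D_qE_i$ has a pure filtration with pieces $E_{i,j}D_{q-\alpha_{i,j}}$ for $j=1,\dots,m$. Both are compatible with the dot.

*Proof.* We have $D_qF_i=R^q[t]/(\prod_j\chi_{i+1,j}(t))$. Filter it by the ideals generated by $\prod_{l<j}\chi_{i+1,l}(t)$. The pieces are the $R^q[t]/(\chi_{i+1,j}(t))$, as claimed.

Write $R\otimes_{R^q}D_q=R_a$. After this extension of scalars, the filtration refines to one with pieces $R_{a[r]}$. Here $a_r=i+1$, the sequence $a[r]$ has this entry replaced by $i$, and $r$ increases from bottom to top. These sequences increase lexicographically. Purity follows from (i), (ii) and Lemma 3.

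For $E_i$, use the ideals generated by $\prod_{l>j}\chi_{i,l}(t)$. Now an entry $i$ is replaced by $i+1$, and $r$ decreases from bottom to top. The sequences again increase lexicographically. ∎

**Lemma 5.** For each $p\in\Xi_\mu$ there are $G_p\in\mathcal S(\bar p,\mu)$ and a pure exact sequence $0\to K_p\to G_p\to D_p\to0$, with $K_p$ supported on $\{q\succ p\}$.

*Proof.* Let the $p^j$ have $N$ parts, and start with $R^p=D_{\hat p}$. Right tensoring by $F_s$ moves one variable of the right-hand composition from position $s+1$ to position $s$.

Perform stages $j=m-1,\dots,1$. In stage $j$, for $i=1,\dots,N$ in turn, move the $p_i^j$ variables at position $(m-j)N+i$ to position $i$, using successive powers $F_s^{p_i^j}$. This gives $B\in\mathcal S(\bar p,\mu)$. By Lemma 4, $B$ has a pure filtration whose pieces record which factor makes each move.

During stage $j$ only factors $\ge j$ can move. After that stage, their total weight is $p^j+\dots+p^m$. Later moves can only increase this weight in the dominance order, and do so strictly if one of these factors moves again. So every piece has a label $q\succeq p$, with equality only if factor $j$ makes every move of stage $j$, for all $j$.

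That choice gives the top piece, by Lemma 4. In it, each factor only moves whole blocks into positions that are empty in that factor. The piece is therefore $YD_p$, where $Y$ is a nonzero sum of shifts of the identity bimodule.

Every endomorphism of $B$ preserves the kernel of $B\to YD_p$, by supports. By purity and (1), the resulting map $\operatorname{End}(B)\to\operatorname{End}(Y)$ is surjective. In degree zero these algebras are finite-dimensional, so idempotents lift. Lift a projection onto one copy of the identity, and let $G_p$ be its image, suitably shifted. ∎

Let $\mathcal F(\nu,\mu)$ be the category of bimodules having a pure filtration with pieces $XD_p$, where $p\in\Xi_\mu$ and $X\in\mathcal S_L(\nu,p)$. Part (1) below is a singular analogue of the parabolic filtration theorem of Xie and Zhou [XZ].

**Proposition 6.**

1. For $M\in\mathcal F(\nu,\mu)$ we have $\Gamma_{\succeq p}M/\Gamma_{\succ p}M=M_pD_p$ with $M_p\in\mathcal S_L(\nu,p)$. For every maximal chain of upper sets $U\subset\Xi_\mu$, the filtration $(\Gamma_UM)$ is pure with pieces $M_pD_p$. These identifications are natural in $M$ and commute with left tensoring by $\mathcal S_L$.
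2. $\mathcal F$ is closed under summands and right tensoring by singular Soergel bimodules, and $\mathcal S(\bar\nu,\mu)\subset\mathcal F(\nu,\mu)$.
3. The functor $M\mapsto M_p$ sends pure exact sequences in $\mathcal F$ to split exact sequences.
4. Every $B\in\mathcal S(\bar\nu,\mu)$ is a summand of $\bigoplus_pB_pG_p$.

*Proof.* (1) A pure extension $0\to X'D_q\to M'\to XD_p\to0$ splits unless $q\succ p$. Indeed, the map $XG_p\to XD_p$ lifts to $M'$ by purity. If $q\not\succ p$, the lift kills $XK_p$ by supports, and gives a section.

We can therefore sort a defining filtration of $M$ along any given chain, merging pieces with equal labels. This preserves purity, since the pieces do not change. By supports, the steps of the sorted filtration are the $\Gamma_UM$.

If $p$ is minimal in $U$, the natural map
$$\Gamma_{\succeq p}M/\Gamma_{\succ p}M\longrightarrow\Gamma_UM/\Gamma_{U\setminus\{p\}}M$$
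is injective. Both sides are isomorphic to the sum of the original pieces labelled $p$, so the map is bijective by graded dimension. Naturality follows from (1).

(2) The functors $\Gamma_U$ are additive, so closure under summands follows from part (1) and equation (1). The rest follows from Lemmas 1 and 4, starting from $D_{\hat\nu}$.

(3) Let $0\to M'\to M\to M''\to0$ be pure. By purity, $M''_pG_p\to M''_pD_p$ lifts to $\Gamma_{\succeq p}M''$, and then to $M$. Applying $(-)_p$ gives a section of $M_p\to M''_p$. The map $M'_p\to M_p$ is injective because $\Gamma_UM'=M'\cap\Gamma_UM$. Concatenating filtrations of $M'$ and $M''$ shows that graded dimensions add, which gives exactness in the middle.

(4) Lift each $B_pG_p\to B_pD_p$ to $\Gamma_{\succeq p}B$, and let $f:\bigoplus_pB_pG_p\to B$ be the sum of the lifts. We claim that every map $B\to\Gamma_UB$ factors through $f$. For $p$ minimal in $U$, the induced map to $B_pD_p$ lifts to $B_pG_p$ by Lemma 5. The difference lands in $\Gamma_{U\setminus\{p\}}B$, so the claim follows by induction. Apply it to the identity of $B$. ∎

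For $B\in\mathcal S(\bar\nu,\mu)$ and $M\in\mathcal F(\nu',\mu)$, put
$$H(B,M)=(MB^\vee)_{\hat\nu}\in\mathcal S_L(\nu',\nu).$$
Since $\hat\nu$ is the largest label, this is the sub-bimodule of $MB^\vee$ supported on $\hat\nu$. Thus
$$\operatorname{Hom}(XB,M)=\operatorname{Hom}(X,H(B,M))\qquad(X\in\mathcal S_L(\nu',\nu)).\tag{2}$$
We normalize the shift of $B^\vee$ so that (2) preserves degrees. So $H$ is an internal Hom in the sense of Ostrik [O].

By Proposition 6, $H(B,-)$ commutes with left tensoring by $\mathcal S_L$ and sends pure sequences in $\mathcal F$ to split sequences. Equations (1), (2) and Lemma 5 give
$$H(G_p,D_p)=R^p,\qquad H(G_p,D_q)=0\text{ unless }q\succeq p.\tag{3}$$

## 5. The tensor product

Let $\mathcal C^j$ be a module of degree $n_j$, and put $\Xi=\prod_jP(k,n_j)$. Morphism spaces between outer tensor products are the tensor products of the morphism spaces. Hence $\mathcal S_L$, restricted to labels in $\Xi$, acts on $\mathcal C=\bigoplus_{p\in\Xi}\mathcal C_p$. The acting functors are exact and have exact adjoints, so they preserve projectives.

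**Definition.** For $\mu\in P(k,n)$, let
$$\mathcal T_\mu=\operatorname{Fun}_{\mathcal S_L}\Big(\bigoplus_{\nu\in\Xi}\mathcal S(\bar\nu,\mu),\ \mathcal C\Big),\qquad\mathcal T=\bigoplus_\mu\mathcal T_\mu.$$
An object of $\mathcal T_\mu$ is a family of linear functors $\Phi:\mathcal S(\bar\nu,\mu)\to\mathcal C_\nu$ with natural, associative and unital isomorphisms $\Phi(XB)\cong X\Phi(B)$ for $X\in\mathcal S_L$. Morphisms are compatible natural transformations. A bimodule $G\in\mathcal S(\mu',\mu)$ acts by
$$(G\Phi)(B)=\Phi(BG).$$

Since $\mathcal S_L$ acts exactly, $\mathcal T$ is abelian, with kernels and cokernels computed pointwise. The action is exact. The ideal $\Lambda_+$ acts by zero, because it does so on $\mathcal C$.

### Projective objects

For $B\in\mathcal S(\bar\nu,\mu)$ and $Z\in\mathcal C_\nu$, put $P(B,Z)=H(B,-)Z\in\mathcal T_\mu$. The Yoneda lemma takes the form
$$\operatorname{Hom}_{\mathcal T}(P(B,Z),\Phi)=\operatorname{Hom}_{\mathcal C}(Z,\Phi(B)).\tag{4}$$
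Explicitly, a map $Z\to\Phi(B)$ gives the transformation
$$H(B,B')Z\to H(B,B')\Phi(B)\cong\Phi(H(B,B')B)\to\Phi(B').$$
The inverse evaluates at $B$ and precomposes with the unit $R^\nu\to H(B,B)$.

So $P(B,Z)$ is projective when $Z$ is. By Proposition 6(4), the exact functor $\Phi\mapsto(\Phi(G_p))_{p\in\Xi_\mu}$ kills no nonzero object, and is therefore faithful. Hence $\mathcal T_\mu$ has finite-dimensional Hom spaces and objects of finite length. If $A_p$ is a projective generator of $\mathcal C_p$, then $\bigoplus_pP(G_p,A_p)$ is a projective generator of $\mathcal T_\mu$.

Thus $\mathcal T$ is a module of degree $n$, and in particular a finite categorification.

### Proof of (a)

Define exact functors $\Delta_p:\mathcal C_p\to\mathcal T_\mu$ and $\pi_p:\mathcal T_\mu\to\mathcal C_p$ by
$$(\Delta_pZ)(B)=B_pZ,\qquad\pi_p\Phi=\Phi(G_p).$$
For a lower set $I\subset\Xi_\mu$, let $\mathcal T_I$ be the Serre subcategory on which $\pi_q$ vanishes for all $q\notin I$. By Lemma 5, $\Delta_p$ lands in $\mathcal T_{\preceq p}$ and $\pi_p\Delta_p=\mathrm{id}$.

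Apply $H(B,-)$ to the natural pure filtration $(\Gamma_UB')$. The result is split for each $B'$, so it gives a filtration of $P(B,Z)$ in $\mathcal T_\mu$. Its pieces are
$$B'\longmapsto H(B,B'_qD_q)Z=B'_qH(B,D_q)Z,$$
that is, the objects $\Delta_q(H(B,D_q)Z)$. By (3), we obtain a surjection
$$P(G_p,Z)\twoheadrightarrow\Delta_pZ\tag{5}$$
whose kernel is filtered by objects $\Delta_qZ_q$ with $q\succ p$. If $Z$ is projective, so are the $Z_q$.

By (4) and (5), $\pi_q\Phi=0$ implies $\operatorname{Hom}(\Delta_qZ',\Phi)=0$ for all $Z'$. Consequently
$$\operatorname{Hom}(\Delta_pZ,\Phi)=\operatorname{Hom}(Z,\pi_p\Phi)\quad\text{if }\pi_q\Phi=0\text{ for all }q\succ p.\tag{6}$$
So on $\mathcal T_{\preceq p}$ the exact functor $\pi_p$ has the left adjoint $\Delta_p$, and the unit is the identity. Hence $\Delta_p$ is fully faithful, and $\pi_p$ is a Serre quotient functor with kernel $\mathcal T_{\prec p}$.

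Every simple object $\Phi$ belongs to a unique stratum. Indeed, choose $p$ maximal with $\pi_p\Phi\ne0$. By (6), $\Phi$ is a quotient of $\Delta_p\pi_p\Phi$, so it lies in $\mathcal T_{\preceq p}$. It follows that $\mathcal T_I$ is generated by the simple objects with labels in $I$.

For an upper set $U$, the step indexed by $U$ in the filtration of $P(G_p,Z)$ has no nonzero maps to $\mathcal T_{\Xi_\mu\setminus U}$, while the quotient by it lies in that subcategory. The filtration is therefore preserved by all endomorphisms, and passes to summands. By full faithfulness, a summand of $\Delta_qZ_q$ is $\Delta_q$ of a summand of $Z_q$.

If $Z$ is indecomposable projective, the top piece $\Delta_pZ$ is indecomposable, so it belongs to one indecomposable summand of $P(G_p,Z)$. This summand is its projective cover and has the required filtration. Discarding the labels with $\mathcal C_p=0$ completes the proof. ∎

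### Proof of (b)

Let $p\in\Xi_\mu$ and $M\in\mathcal F(\nu,\mu-\alpha_i)$. Tensor the filtration $(\Gamma_UM)$ with $F_i$ and apply $(-)_p$. By Proposition 6, this gives a split filtration of $(MF_i)_p$ with pieces $M_q(D_qF_i)_p$. By Lemma 4, the only pieces that can be nonzero are
$$M_{p-\alpha_{i,j}}F_{i,j}\qquad(j=1,\dots,m).\tag{7}$$
They occur in this order, since $p-\alpha_{i,1}\succ\dots\succ p-\alpha_{i,m}$.

This filtration is natural in $M$ and compatible with $\mathcal S_L$ and with the dot. Being split, it remains a filtration when applied to $Z\in\mathcal C_p$. Since $(F_i\Delta_pZ)(B)=(BF_i)_pZ$, we obtain the required filtration of $F_i\Delta_p$. The proof for $E_i$ is the same, using $p+\alpha_{i,m}\succ\dots\succ p+\alpha_{i,1}$.

By (a), the map $[\mathcal C]\to[\mathcal T]$ induced by the $\Delta_p$ is unitriangular in the bases of simple objects. It is thus an isomorphism, and the filtrations show that it is $\mathfrak{sl}_k$-linear. ∎

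## 6. Proof of (c)

### Functoriality

Exact module functors on the factors induce an $\mathcal S_L$-module functor on $\mathcal C$. Postcomposition gives an exact module functor on $\mathcal T$. This respects composition and natural transformations of module functors.

### Associativity

We use a standard criterion. A right exact functor between finite abelian categories is an equivalence if it maps a generating family of projectives fully faithfully onto a generating family of projectives.

Divide $\{1,\dots,m\}$ into consecutive groups $J_a$, and let $L'\supset L$ be the corresponding Young subgroup. Write $\Xi',H',P'$ for the constructions attached to $L'$. A label for $L$ gives one for $L'$ by concatenation within each group. For $p\in\Xi'$ put
$$\mathcal D_p=\operatorname{Fun}_{\mathcal S_L}\Big(\bigoplus_{\nu\in\Xi}\mathcal S_{L'}(\nu,p),\ \mathcal C\Big).$$

Formula (4) holds in $\mathcal D=\bigoplus_p\mathcal D_p$, with the same proof. By (2), $H$ commutes with outer tensor products. So the $\mathcal S_{L'}$-module functor
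$$\boxtimes_a\Big(\bigotimes_{j\in J_a}\mathcal C^j\Big)\longrightarrow\mathcal D$$
given by outer products of functors sends $\boxtimes_aP(X_a,Z_a)$ to $P(\boxtimes_aX_a,\boxtimes_aZ_a)$. By (4) and the criterion, it is an equivalence.

The weight $\mu$ part of the iterated tensor product is therefore $\operatorname{Fun}_{\mathcal S_{L'}}(\bigoplus_{p\in\Xi'}\mathcal S(\bar p,\mu),\mathcal D)$. Define an exact module functor $\Theta$ from $\mathcal T$ to the iterated product by
$$(\Theta\Phi)(B)(X)=\Phi(XB).$$

For $Y\in\mathcal S_L$ and $X,X'\in\mathcal S_{L'}$, formula (2) for $L'$ gives
$$\operatorname{Hom}(YXB,X'B')=\operatorname{Hom}(YX,X'H'(B,B')).$$
Thus the canonical map $H(X,X'H'(B,B'))\to H(XB,X'B')$ is an isomorphism. This says that the map
$$P'(B,P(X,Z))\longrightarrow\Theta P(XB,Z)$$
corresponding to the unit under (4) is an isomorphism. By (4) again,
$$\operatorname{Hom}(P(XB,Z),\Phi)=\operatorname{Hom}(Z,\Phi(XB))=\operatorname{Hom}(\Theta P(XB,Z),\Theta\Phi),$$
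and the composite bijection is induced by $\Theta$.

For projective $Z$, the objects $P'(B,P(X,Z))$ generate the iterated product. The objects $P(XB,Z)$ generate $\mathcal T$, by Proposition 6(4) for $L'$. Hence $\Theta$ is an equivalence. For a single factor the construction returns that factor, by evaluation at the identity bimodule. This proves associativity.

### The unit

Let $\mathcal T$ be $\mathcal A\otimes\mathbf 1$ or $\mathbf 1\otimes\mathcal A$, and let $j$ be the position of $\mathcal A$. Each weight has at most one nonzero stratum, so $\Delta:\mathcal A\to\mathcal T$ is an equivalence. By (b), there are isomorphisms $F_i\Delta\cong\Delta F_i$ compatible with dots. We check that they are compatible with crossings.

Only the $j$-th piece of (7) acts nontrivially. Iterating gives isomorphisms
$$(MF_iF_l)_pZ\cong M_qF_{i,j}F_{l,j}Z,\qquad q=p-\alpha_{i,j}-\alpha_{l,j},$$
natural in $M\in\mathcal F$. The maps $M\leftarrow\Gamma_{\succeq q}M\to M_qD_q$ induce isomorphisms on the right side, and hence on both sides. By $\mathcal S_L$-linearity it is thus enough to treat $M=D_q$.

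By the proof of Lemma 4, the identification $F_{i,j}F_{l,j}\cong(D_qF_iF_l)_p$ sends a polynomial $f(t_1,t_2)$ to the class of $\varphi_i(t_1)\varphi_l(t_2)f(t_1,t_2)$. Here $\varphi_i=1$ if $j=1$, and $\varphi_i=\chi_{i+1,1}$ if $j=2$. The coefficients of these polynomials are left scalars, because only factor $j$ moves. For $i\ne l$, interchanging $t_1,t_2$ turns this multiplier into the one for $F_lF_i$. For $i=l$, it is symmetric and commutes with divided differences. So the identification respects crossings, by (U1).

As $\Delta$ is an equivalence, the adjoint maps for the $E_i$ are also invertible. Hence $\Delta$ is an equivariant equivalence.

### Independence of the degrees

By the last step and Proposition 2, both $\mathcal A\otimes\mathbf 1$ and $\mathbf 1\otimes\mathcal A$ are equivalent, as modules, to $\mathcal A$ with its degree increased by $k$. So increasing one $n_j$ by $k$ inserts a factor $\mathbf 1$. By associativity, this factor can be moved to the end, giving $\mathcal T\otimes\mathbf 1$. This is equivariantly equivalent to $\mathcal T$.

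For arbitrary finite categorifications, decompose each factor according to cosets of the root lattice, apply Proposition 2, and distribute the product over these sums. The construction is additive in each factor, and we have just shown that it does not depend on the chosen degrees. This proves (a)–(c) in general. ∎

## 7. Gradings and the irreducible case

### Proof of (d)

Let $v$ raise degrees by one. The 2-functor $\Psi$ preserves degrees when the bimodules $E_i$ and $F_i$ with target $\mu$ are shifted by $v^{1-\mu_i}$ and $v^{1-\mu_{i+1}}$, respectively.

Suppose the factors are module categories over graded algebras, with $\mathcal U$ acting by graded bimodules and maps of the standard degrees. The actions given by Proposition 2 are then graded. Define $\mathcal T^{\mathrm{gr}}$ using degree-preserving module functors to graded modules.

The filtrations, lifts and idempotents of §§3–4 can all be taken homogeneous, so §5 applies to $\mathcal T^{\mathrm{gr}}$. By (4), $\mathcal T_\mu$ and $\mathcal T_\mu^{\mathrm{gr}}$ are the categories of ungraded and graded modules over the same graded algebra
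$$\bigoplus_{p,q\in\Xi_\mu}\operatorname{Hom}_{\mathcal C}(A_p,H(G_q,G_p)A_q).$$
In both cases a 1-morphism $G$ acts through the graded bimodule $\bigoplus_{p,q}\operatorname{Hom}_{\mathcal C}(A_p,H(G_q,G_pG)A_q)$. So $\mathcal T^{\mathrm{gr}}$ is a graded lift of $\mathcal T$.

From the degrees of the generators of the ideals in Lemma 4, the $j$-th pieces of $E_i\Delta_p$ and $F_i\Delta_p$ are shifted by the exponents
$$\sum_{l>j}p_i^l-\sum_{l<j}p_i^l\qquad\text{and}\qquad\sum_{l<j}p_{i+1}^l-\sum_{l>j}p_{i+1}^l.$$
Replace $\Delta_p$ by $v^{s(p)}\Delta_p$, where $s(p)=-\sum_{l<j}\sum_{a>b}p_a^lp_b^j$. We have
$$s(p)-s(p\pm\alpha_{i,j})=\pm\Big(\sum_{l<j}p_{i+1}^l-\sum_{l>j}p_i^l\Big).$$
The exponents become $-\sum_{l<j}(p_i^l-p_{i+1}^l)$ and $\sum_{l>j}(p_i^l-p_{i+1}^l)$, as claimed. ∎

### Proof of (e)

For minimal factors, (a) and (b) give the axioms (TPC1)–(TPC3) of [LW]. The category $\mathcal Q_I^{\boldsymbol\lambda}$ satisfies the same axioms by [SS, Theorem 1.1]. By [LW, Theorem A], every category satisfying them is equivariantly equivalent to Webster's category for $\boldsymbol\lambda$. ∎

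## References

[B] J. Brundan, *On the definition of Kac–Moody 2-category*, Math. Ann. 364 (2016), 353–372.

[BL] A. Beliakova, A. Lauda, *Categorified quantum $\mathfrak{sl}_2$ is an inverse limit of flag 2-categories*, Transform. Groups 19 (2014), 1–26.

[ER] M. Ebert, R. Rouquier, *Higher tensor product for $\mathfrak{sl}_2$ and Webster algebras*, preprint, 2025.

[KL] M. Khovanov, A. Lauda, *A categorification of quantum $\mathfrak{sl}(n)$*, Quantum Topol. 1 (2010), 1–92.

[LW] I. Losev, B. Webster, *On uniqueness of tensor products of irreducible categorifications*, arXiv:1303.1336.

[M1] M. McMillan, *A tensor 2-product of 2-representations of $\mathfrak{sl}_2^+$*, arXiv:2209.06782.

[M2] M. McMillan, *Tensor 2-product for $\mathfrak{sl}_2$: extensions to the negative half*, J. Algebra 651 (2024), 119–186.

[MT] V. Miemietz, F. Torzewska, *Tensor products of 2-representations*, arXiv:2610.38460.

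[O] V. Ostrik, *Module categories, weak Hopf algebras and modular invariants*, Transform. Groups 8 (2003), 177–206.

[R] R. Rouquier, *2-Kac–Moody algebras*, arXiv:0812.5023.

[So] W. Soergel, *Kazhdan–Lusztig-Polynome und unzerlegbare Bimoduln über Polynomringen*, J. Inst. Math. Jussieu 6 (2007), 501–525.

[SS] A. Sartori, C. Stroppel, *Categorification of tensor product representations of $\mathfrak{sl}_k$ and category $\mathcal O$*, arXiv:1407.4267.

[W1] B. Webster, *Knot invariants and higher representation theory*, arXiv:1309.3796.

[W2] B. Webster, *Comparison of canonical bases for Schur and universal enveloping algebras*, arXiv:1503.08734.

[Wi] G. Williamson, *Singular Soergel bimodules*, arXiv:1010.1283.

[XZ] X. Xie, Q. Zhou, *Parabolic filtrations of Soergel bimodules*, arXiv:2610.33490.
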